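\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bN}{\mathbf N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\dd}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{The Wright--Fisher heat equation has no strong solution}
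\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stochastic heat equation with Wright--Fisher noise describes the frequency of an allele in a population spread along a line. Its solution is known to be unique in law. We prove that the solution is not a function of the white noise that drives it.
\begin{itemize}
\item For every bounded drift and on every time interval, the only possible strong solutions are the constants $0$ and $1$. In particular, pathwise uniqueness fails for the stochastic Fisher--KPP equation from every other continuous initial condition.
\item Strong solutions are likewise absent for the Fleming--Viot density, for mutually catalytic and symbiotic branching, and for general scalar equations whose noise coefficient has a square-root zero.
\end{itemize}
These facts follow from one local theorem: a solution that is adapted to the noise cannot reach zero for the first time at a point where its branching rate is positive. The theorem assumes neither a branching property, nor a dual process, nor uniqueness in law.
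\end{abstract}

\maketitle

\section{Introduction}

This paper concerns one-dimensional stochastic heat equations whose noise coefficient vanishes like a square root. They arise as scaling limits of spatial population models \cite{S88,MT95,P02} and are the standard model for the effect of noise on a travelling front \cite{MMQ11}. For the main examples, duality gives uniqueness in law. It is an old question whether the noise also determines the solution.

We give a negative answer for the Wright--Fisher equation, the Fleming--Viot density and mutually catalytic branching. The proof resembles the scheme by which Caravenna, Sun and Zygouras \cite{CSZ16} showed that the continuum disordered pinning model is singular with respect to its reference law. The answer has three features:
\begin{itemize}
\item It holds for \emph{all non-trivial initial conditions} and on arbitrarily short time intervals, cf.\ Theorem~\ref{T:WF}.
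\item It is \emph{insensitive to the drift}, and extends to systems, cf.\ Theorems~\ref{T:scalar} and~\ref{T:systems}.
\item It comes from a \emph{local obstruction} at the zeros of the solution, cf.\ Theorem~\ref{T:local}.
\end{itemize}

We write $p_t(x):=(2\pi t)^{-1/2}e^{-x^2/2t}$, and $P_t$ for the heat semigroup. We set $\la\mu,\varphi\ra:=\int\varphi\,\dd\mu$ and identify a function with the measure of which it is the density. Constants $c,C\in(0,\infty)$ may change from line to line.

\subsection{Heat equations with square-root noise}

Let $W$ be a white noise on $[0,\infty)\times\R$, and consider
\begin{equation}\label{eq:spde}
\partial_tu=\tfrac12\partial_x^2u+b(u)+\sigma(u)\dot W .
\end{equation}
A \emph{solution on $(0,T)$} is a continuous field $u\ge0$ on $(0,T)\times\R$, adapted to a filtration in which $W$ is a white noise, such that
\begin{equation}\label{eq:weak}
\dd\la u_t,\varphi\ra=\big(\tfrac12\la u_t,\varphi''\ra+\la b_t,\varphi\ra\big)\dd t+\int_\R\varphi(x)\,\sigma_t(x)\,W(\dd t,\dd x)
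\qquad\text{for all }\varphi\in C_c^\infty ,
\end{equation}
with $b_t=b(u_t)$ and $\sigma_t=\sigma(u_t)$. We also impose the usual growth condition: a.s., $e^{-\lambda|x|}u(t,x)$ is bounded on $J\times\R$ for all $\lambda>0$ and all compact $J\subset(0,T)$.

Our main example is the \emph{Wright--Fisher equation}
\begin{equation}\label{eq:WF}
\partial_tu=\tfrac12\partial_x^2u+b(u)+\sqrt{u(1-u)}\,\dot W,\qquad 0\le u\le1 .
\end{equation}
For $b=0$ this is the continuum stepping stone model, and for $b(u)=u(1-u)$ it is the stochastic Fisher--KPP equation. Solutions exist from every continuous initial condition if $b$ is Lipschitz and $b(0)\ge0\ge b(1)$ \cite{S88,S94}; see \cite{KT26} for a class of measurable drifts. The choice $b=0$, $\sigma(u)=\sqrt u$ in \eqref{eq:spde} gives the density of \emph{super-Brownian motion} \cite{KS88,R89}.

Two further classical equations are not of the form \eqref{eq:spde}. The \emph{symbiotic branching model} \cite{EF04} is the system
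\begin{equation}\label{eq:SB}
\partial_tu=\tfrac12\partial_x^2u+\sqrt{uv}\,\dot W^1,\qquad
\partial_tv=\tfrac12\partial_x^2v+\sqrt{uv}\,\big(\varrho\dot W^1+\sqrt{1-\varrho^2}\,\dot W^2\big),
\end{equation}
where $W^1,W^2$ are independent white noises. For $\varrho=0$ it is mutually catalytic branching \cite{DP98}. The density of the \emph{Fleming--Viot process} \cite{KS88} solves
\begin{equation}\label{eq:FV}
\partial_tv=\tfrac12\partial_x^2v+\sqrt v\,\dot W-v\,\la\sqrt v,\dot W\ra,\qquad\la v_t,1\ra=1 .
\end{equation}
Solutions of \eqref{eq:SB} and \eqref{eq:FV} are defined as for \eqref{eq:spde}.

\subsection{Strong solutions and pathwise uniqueness}

A solution is \emph{strong} if it is adapted to the augmented filtration of the driving noise. \emph{Pathwise uniqueness} holds if any two solutions with the same filtration, noise and initial condition agree a.s. By the Yamada--Watanabe theorem (see \cite{K14} for a general form), if a solution exists from a given deterministic initial condition and pathwise uniqueness holds, then that solution is strong.

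Pathwise uniqueness for \eqref{eq:spde} holds when $b$ is Lipschitz and $\sigma$ is H\"older of exponent larger than $\frac34$ \cite{MP11}; the endpoint is treated in \cite{LXY26}. Below $\frac34$ it can fail for signed solutions \cite{MMP14}. For non-negative solutions, the first counterexamples used immigration: see \cite{BMP10} for $\sigma(u)=u^p$ with $p<\frac12$, and Chen \cite{C15} for $\sigma(u)=\sqrt u$.

The closest earlier work is the recent preprint \cite{SBM26}. It disproves pathwise uniqueness for super-Brownian motion without immigration, in the setting of continuous initial data with compact support. We claim no novelty for the failure of pathwise uniqueness in that equation. Non-uniqueness has also just been proved for the rough Heston model \cite{H26,N26}. Both of these models are affine, that is, they have a branching property. Equations \eqref{eq:WF}, \eqref{eq:SB} and \eqref{eq:FV} do not, and to our knowledge the question was open for all three.

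\subsection{Main results}

Our first result settles the Wright--Fisher case.

\begin{theorem}[Wright--Fisher equation]\label{T:WF}
Let $b:[0,1]\to\R$ be bounded and Borel, and let $T>0$. Every strong solution of \eqref{eq:WF} on $(0,T)$ is a.s.\ identically $0$ or identically $1$.

In particular, if $b$ is Lipschitz and $b(0)\ge0\ge b(1)$, then pathwise uniqueness fails on $[0,T)$ for every continuous $u_0:\R\to[0,1]$ other than the constants $0$ and $1$.
\end{theorem}

What matters is the behavior of the noise coefficient at a zero. Assume that $b$ and $\sigma$ are Borel and that, for all $u\ge0$,
\begin{equation}\label{eq:ass}
\begin{gathered}
-C(1+u)^C\le b(u)\le C(1+u),\qquad|\sigma(u)|\le C(1+u),\\
\sigma(u)^2=u\,A(u)\quad\text{with $A$ continuous and $A(0)>0$.}
\end{gathered}
\end{equation}
Let $u_*:=\inf\{u:A(u)=0\}\in(0,\infty]$.

\begin{theorem}[General square-root zeros]\label{T:scalar}
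Under \eqref{eq:ass}, a strong solution of \eqref{eq:spde} on $(0,T)$ a.s.\ takes no value in $(0,u_*)$. In particular, it vanishes identically if $u_*=\infty$.
\end{theorem}

This covers, for instance, the contact process limit $b(u)=\lambda u-u^2$, $\sigma(u)=\sqrt u$ of \cite{MT95}, the coefficient $\sigma(u)=\sqrt{u+u^2}$, and super-Brownian motion started from any non-zero finite measure.

\begin{theorem}[Symbiotic branching and Fleming--Viot]\label{T:systems}
Let $T>0$.
\begin{enumerate}
\item[(i)] If $\varrho\in(-1,1)$ and $(u,v)$ is a strong solution of \eqref{eq:SB} on $(0,T)$, then a.s.\ $u\equiv0$ or $v\equiv0$.
\item[(ii)] Equation \eqref{eq:FV} has no strong solution on $(0,T)$.
\end{enumerate}
\end{theorem}

We now state the local result behind these theorems. Let $W=(W^j)_{j\ge1}$ be a sequence of independent white noises, and let $(\cF_t)$ be \emph{the augmented filtration generated by $W$}. In \eqref{eq:weak} we now allow $b$ and $\sigma$ to be predictable fields. The field $\sigma$ takes values in $\ell^2$, and $\sigma W$ stands for $\sum_j\sigma^jW^j$.

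\begin{theorem}[Strong solutions do not reach zero]\label{T:local}
Let $I$ be an open interval. Let $u,a,\beta\ge0$ be continuous $(\cF_t)$-adapted fields on $[0,T]\times I$. Assume that \eqref{eq:weak} holds for $\varphi\in C_c^\infty(I)$, with $(\cF_t)$-predictable coefficients satisfying
\[
|b|\le\beta,\qquad|\sigma|^2=a\,u .
\]
Fix $x_0\in I$ with $u(0,x_0)>0$, and let $T_0:=\inf\{t:u(t,x_0)=0\}$. Then $a(T_0,x_0)=0$ a.s.\ on $\{T_0<T\}$.
\end{theorem}

We call $a$ the \emph{branching rate}. Theorems~\ref{T:WF}--\ref{T:systems} follow once we check that solutions of those equations do reach zero, with positive probability, at a point where $a>0$.

\subsection{Discussion and perspectives}

We describe the method and comment on the scope of the results.

\step{1. (The scheme of the proof).}
In \cite{CSZ16}, the dependence of a continuum model on white noise is described by Wiener chaos expansions. To prove singularity, the authors cover a random fractal set by small pieces and rescale each piece to unit size. Every piece then causes a small loss in a fractional moment. The losses add up to a divergent sum because the dimension $\alpha$ of the set exceeds the exponent $2\alpha-1$ of one loss. We use no theorem of \cite{CSZ16}, but our argument has a similar shape.

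Our pieces are \emph{islands}, that is, lumps of mass between two almost empty gaps. The loss is the sensitivity of the mass of an island to a small perturbation of the noise. With positive probability, an island of mass one contains $\delta^{-\gamma}$ islands of mass $\delta$, in each of about $\delta^{-1}$ time slices. If each small island has sensitivity $\delta$, together they change the total mass by about $\delta^{1-\gamma/2}$. We show that the large island then has sensitivity much larger than $\delta$. This gain lets us halve the perturbation indefinitely without losing sensitivity, which is impossible for a function of the noise.

\step{2. (Sources).}
Correlated copies of a noise were used to rule out strong solutions by Tsirelson \cite{T97} and Warren \cite{W99}. Small clusters are the source of separation in \cite{MMP14,C15}. The idea that pathwise uniqueness should depend on the size of the boundary of the zero set is due to Mytnik and Perkins, as reported in \cite{HP19}. Our exponent $\gamma>0$ comes from the killed Ornstein--Uhlenbeck operator with which that boundary was studied in \cite{MMP17,HP19}. The ingredients we add are the amplification estimate of Lemma~\ref{L:amp}, the count of islands, and the bootstrap of Section~\ref{S:sens}.

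\step{3. (Locality of the noise).}
Xiong \cite{X13} obtained super-Brownian motion and the Fleming--Viot process as strong solutions of different equations, written for their distribution functions. There is no conflict with our results, since his noise is indexed by cumulative mass and not by position. We use the indexing by position in \eqref{eq:H}, where it prevents the contributions of distinct islands from cancelling.

\step{4. (Approximations).}
A limit in probability of adapted fields is adapted. Hence no adapted scheme built from $W$ alone, such as finite differences or a Lipschitz regularization of $\sigma$, converges in probability to a non-trivial solution of \eqref{eq:WF}.

\step{5. (The quenched law).}
We prove that the conditional law of $u$ given $W$ is not a.s.\ a point mass. We do not prove that it has no atoms. It would be interesting to describe this law as explicitly as the quenched law in \cite{CSZ16}.

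\subsection{Organization of the paper}
\begin{itemize}
\item Section~\ref{S:models} introduces local models and their islands.
\item Section~\ref{S:sens} contains the main argument, on the noise sensitivity of an island.
\item Section~\ref{S:proofs} proves Theorem~\ref{T:local}, and then Theorems~\ref{T:WF}--\ref{T:systems}.
\item Appendix~\ref{A:SBM} counts the islands of super-Brownian motion.
\end{itemize}

\section{Local models and their islands}\label{S:models}

Near a zero where $a>0$, a solution looks like super-Brownian motion. In this section we define a class of such processes which is stable under restarting and zooming in. We work with the noise $W$ and the filtration $(\cF_t)$ of Theorem~\ref{T:local}. In particular, $\cF_0$ is trivial.

\subsection{Definitions and basic properties}

\begin{definition}\label{D:model}
Let $\eps\in(0,\frac14]$. An \emph{$\eps$-model} consists of a number $L\ge1/\eps$, a bounded stopping time $\tau>0$, a continuous adapted field $u\ge0$ and predictable fields $b,\sigma$ on $[0,\tau]\times[-L,L]$. We require that \eqref{eq:weak} holds up to time $\tau$ for $\varphi\in C_c^\infty(-L,L)$, and that
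\begin{equation}\label{eq:model}
u\le L^2,\qquad|b|\le\eps,\qquad\big||\sigma|^2-u\big|\le\eps u .
\end{equation}
After time $\tau$ we set $u_t:=u_\tau$, $b:=0$ and $\sigma:=0$.
\end{definition}

Fix smooth cutoffs $\chi=\chi_L$ with values in $[0,1]$, supported in $(-L,L)$ and equal to $1$ on $[-L+1,L-1]$, with $\chi',\chi''$ bounded uniformly in $L$. The \emph{state} of the model is the measure $X_t(\dd x):=\chi(x)u(t,x)\dd x$. For $\varphi\in C^{1,2}$ and $t\le\tau$ we have
\begin{equation}\label{eq:ito}
\dd\la X_t,\varphi_t\ra=\big(\la X_t,\partial_t\varphi_t+\tfrac12\varphi_t''\ra+e_t(\varphi)\big)\dd t+\int\chi\varphi_t\sigma_t\,W(\dd t,\dd x),
\end{equation}
where $e_t(\varphi):=\la b_t,\chi\varphi_t\ra+\la u_t,\chi'\varphi_t'+\frac12\chi''\varphi_t\ra$ satisfies
\begin{equation}\label{eq:err}
|e_t(\varphi)|\le\eps\|\varphi_t\|_{L^1}+CL^2\sup_{|x|\ge L-1}\big(|\varphi_t(x)|+|\varphi_t'(x)|\big).
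\end{equation}
If $\varphi$ and $\varphi'$ have Gaussian decay, this bound is $o_\eps(1)$, meaning that it tends to $0$ with $\eps$, uniformly over all $\eps$-models. In particular, for fixed $z\in\R$,
\begin{equation}\label{eq:mean}
\E\big[\la X_t,p_{4-t}(\cdot-z)\ra;\,t\le\tau\big]\le\la X_0,p_4(\cdot-z)\ra+o_\eps(1),\qquad0\le t\le3 .
\end{equation}

Lemma~\ref{L:sites} in the appendix provides universal constants $R\ge2$ and $\gamma>0$. We set $K:=R+155$. The proof has two small parameters: $\delta$ is chosen first, and $\eps$ is then chosen in terms of $\delta$. \emph{In Sections~\ref{S:models} and~\ref{S:sens} and in the appendix, the constants $c,C$ depend on neither.} We put
\[
\ell:=\log(1/\delta),\qquad n:=\lceil\delta^{-\gamma}\rceil .
\]
We fix a smooth $\psi$ with $\ind_{[-\ell,\ell]}\le\psi\le\ind_{[-\ell-1,\ell+1]}$ and $|\psi''|\le C$. For a measure $\mu$, its \emph{zoom} $\mu^{y,r}$ at the point $y$ and scale $r$ is defined by
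\[
\la\mu^{y,r},\varphi\ra:=r^{-1}\big\la\mu,\varphi\big((\cdot-y)/\sqrt r\big)\big\ra .
\]

\begin{definition}\label{D:island}
A measure $\mu$ on $\R$ is a \emph{seed} if
\[
\la\mu,p_4\ra<K\qquad\text{and}\qquad\mu\big((-K,K)\big)>1/K .
\]
It is an \emph{island} if it is a seed and moreover
\[
1<\la\mu,\psi\ra<2,\qquad\la\mu,p_4(\cdot-\ell)\ra<\delta^3,\qquad\la\mu,p_4(\cdot+\ell)\ra<\delta^3 .
\]
\end{definition}

Let $\cM$ be the space of measures $\mu$ for which $e^{-x^2}\mu(\dd x)$ is finite, with the topology of weak convergence of these finite measures. Let $\cO$ be the set of $\mu\in\cM$ for which there are rational $y_1,\dots,y_n\in(-3K,3K)$, at mutual distances larger than $4\ell\sqrt\delta$, such that each $\mu^{y_i,\delta}$ is an island. For small $\delta$ the set $\cO$ is open, since the inequalities in Definition~\ref{D:island} are strict and the zoomed weights decay faster than $e^{-x^2}$.

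\begin{lemma}[Restarting and zooming]\label{L:restart}
Consider an $\eps$-model, and fix $t\ge0$, $r\in(0,\frac1{16}]$ and $|y|\le L/4$. For a.e.\ realization of the noise up to time $t$ for which $\tau>t$, the field
\[
\tilde u(s,x):=r^{-1/2}u(t+rs,\,y+\sqrt r\,x)
\]
is an $\eps$-model with $\tilde\tau=(\tau-t)/r$, for the noise $\widetilde W(\dd s,\dd x):=r^{-3/4}W(t+r\,\dd s,y+\sqrt r\,\dd x)$. If $1/\eps\ge K+\ell+1$ and $X_t^{y,r}$ is a seed (resp.\ an island), then so is its initial state.
\end{lemma}

\begin{proof}
Once the past is frozen, all fields are adapted functions of $\widetilde W$, which is independent of the past and has the law of $W$. Equation \eqref{eq:weak} holds with $\tilde b=r^{1/2}b$ and $\tilde\sigma=r^{-1/4}\sigma$. Take $\tilde L:=L/(2\sqrt r)\ge2L$. Then $\tilde u\le L^2/\sqrt r\le\tilde L^2$, so \eqref{eq:model} holds. The new initial state is at most $X_t^{y,r}$, and agrees with it on $[-1/\eps,1/\eps]$.
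\end{proof}

The next two statements are all that we need to know about $\eps$-models. Let
\[
t_k:=\tfrac12+3k\delta,\qquad0\le k\le k_*:=\lfloor1/(6\delta)\rfloor .
\]

\begin{proposition}[A seed produces many islands]\label{P:many}
There is $\pi_0>0$ with the following property. If $\delta$ is small and $\eps\le\eps_0(\delta)$, then every $\eps$-model started from a seed satisfies
\[
\P(\tau>t_k,\ X_{t_k}\in\cO)\ge\pi_0-\P(\tau\le t_k),\qquad0\le k\le k_* .
\]
\end{proposition}

Consider a continuous process $M\ge0$ on $[0,3]$ with $M_0$ deterministic and $\dd M=\alpha\,\dd t+\dd N$, where $N$ is a continuous $L^2$ martingale with $N_0=0$ and $\dd\la N\ra=q\,\dd t$. We call $M$ an \emph{$\eta$-Feller process} if
\begin{equation}\label{eq:feller}
\E\int_0^3\big(|\alpha_t|+|q_t-M_t|\big)\dd t\le\eta .
\end{equation}

\begin{lemma}[The mass of an island]\label{L:mass}
Let $\delta$ be small and $\eps\le\eps_0(\delta)$. For an $\eps$-model started from an island, the drift $\alpha$ of $M_t:=\la X_t,\psi\ra$ satisfies $\E\int_0^3|\alpha_t|\dd t\le C\delta^3$. If moreover $\P(\tau<3)\le2\delta^7$, then $M$ is a $C\delta^3$-Feller process.
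\end{lemma}

\subsection{Proof of Proposition~\ref{P:many}}

Let $(Y_t)$ denote super-Brownian motion started from $\mu$. It satisfies $\E e^{-\la Y_t,f\ra}=e^{-\la\mu,V_tf\ra}$, where $V=V_tf$ solves
\begin{equation}\label{eq:V}
\partial_tV=\tfrac12V''-\tfrac12V^2,\qquad V_0=f .
\end{equation}
Proposition~\ref{P:SBM} gives $\pi_0>0$ such that, for small $\delta$ and all $t\in[\frac12,1]$,
\begin{equation}\label{eq:SBMmany}
\P(Y_t\in\cO)\ge2\pi_0\qquad\text{whenever }\ \la\mu,p_4\ra\le K\ \text{ and }\ \mu([-K,K])\ge1/K .
\end{equation}

Fix such a $\delta$ and $t=t_k$. Suppose that the claimed bound fails along a sequence of $\eps$-models with $\eps\to0$. Along a subsequence, their initial states converge vaguely to a measure $\mu$ as in \eqref{eq:SBMmany}. For each model, let $\nu$ be the random measure obtained by running a super-Brownian motion from $X_{t\wedge\tau}$ for a time $t-t\wedge\tau$. Thus $\nu=X_t$ on $\{\tau>t\}$.

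Let $f=e^{-x^2}f_0$, where $f_0\ge0$ is smooth and constant outside a compact set. We have $V_sf\le P_sf$ and, by the Feynman--Kac formula, $|(V_sf)'|\le P_s|f'|$. Both are at most $C_fe^{-x^2/4}$ for $s\le1$. By \eqref{eq:ito}, \eqref{eq:V} and \eqref{eq:model}, the drift of $\exp(-\la X_s,V_{t-s}f\ra)$ for $s\le t\wedge\tau$ is bounded in absolute value by
\[
\eps\,\la X_s,(V_{t-s}f)^2\ra+o_\eps(1).
\]
Using \eqref{eq:mean} with $z=0$, we obtain
\[
\E e^{-\la\nu,f\ra}=e^{-\la X_0,V_tf\ra}+o_\eps(1)\longrightarrow e^{-\la\mu,V_tf\ra}.
\]
The convergence holds because $V_tf=o(p_4)$ at infinity and $\la X_0,p_4\ra<K$. Hence $\nu\to Y_t$ in distribution on $\cM$. Since $\cO$ is open, $\liminf\P(\nu\in\cO)\ge2\pi_0$. On the other hand,
\[
\P(\nu\in\cO)\le\P(\tau>t,\,X_t\in\cO)+\P(\tau\le t)<\pi_0
\]
along our sequence, a contradiction.\qed

\subsection{Proof of Lemma~\ref{L:mass}}

Let $B:=\{\ell\le|x|\le\ell+1\}$. Since $p_{4-t}\ge c$ on $[-1,1]$ for $t\le3$, the bound \eqref{eq:mean} with $z=\pm\ell$ gives $\E[X_t(B);t\le\tau]\le C\delta^3$. For $t\le\tau$,
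\[
|\alpha_t|\le CX_t(B)+2(\ell+1)\eps,\qquad|q_t-M_t|\le\eps M_t+X_t(B),
\]
while $\alpha=q=0$ after $\tau$. This proves the first claim. It also shows that $\E M_t\le3$ and $\E N_3^2\le C$, and that the times $t\le\tau$ contribute at most $C\delta^3$ to \eqref{eq:feller}. The later times contribute at most $3\,\E[M_3;\tau<3]$, and
\[
\E[M_3;\tau<3]\le2\,\P(\tau<3)+\E\int_0^3|\alpha_t|\dd t+\big(\E N_3^2\big)^{1/2}\P(\tau<3)^{1/2}\le C\delta^3 .
\]
This proves the second claim.\qed

\section{Noise sensitivity of an island}\label{S:sens}

In this section we prove that a process adapted to the noise, started from an island, cannot satisfy \eqref{eq:model} for three units of time with probability close to one.

\begin{theorem}[Local models break down]\label{T:break}
There are $\delta>0$ and $\eps_1\in(0,\eps_0(\delta)]$ such that, for $\eps\le\eps_1$, every $\eps$-model started from an island satisfies $\P(\tau<3)\ge\delta^7$.
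\end{theorem}

\subsection{Wiener chaos and amplification}

For $\theta\in[0,1)$ let $W':=\theta W+\sqrt{1-\theta^2}\,W''$, where $W''$ is an independent copy of $W$. A square-integrable function $F$ of the noise has a Wiener chaos expansion $F=\sum_{k\ge0}F_k$, and $\E[F(W)\,|\,W']=\sum_k\theta^kF_k(W')$; see \cite[Ch.~4]{J97}. The \emph{sensitivity} of $F$ is
\[
\cS_\theta(F):=\E\big[(F(W)-F(W'))^2\big]=2\sum_{k\ge1}(1-\theta^k)\,\E[F_k^2].
\]
The series shows that
\begin{equation}\label{eq:sens}
\cS_{1/2}(F)\ge\operatorname{Var}(F),\qquad\cS_{\sqrt\theta}(F)\ge\tfrac12\cS_\theta(F),\qquad\lim_{\theta\uparrow1}\cS_\theta(F)=0 .
\end{equation}
Moreover, for every square-integrable function $\Phi$ of the noise,
\begin{equation}\label{eq:predict}
\E\big[(F(W)-\Phi(W'))^2\big]\ge\sum_{k\ge1}(1-\theta^{2k})\,\E[F_k^2]\ge\tfrac12\cS_\theta(F).
\end{equation}

The next lemma holds in any filtration. It says that a small $L^1$ distance between two Feller processes later produces a \emph{squared} $L^2$ distance of almost the same size, however the two are coupled.

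\begin{lemma}[Amplification]\label{L:amp}
For each $K_1>0$ there is $C=C(K_1)$ with the following property. Let $M,M'$ be $\eta$-Feller processes in a common filtration $(\cG_t)$, and let $S\le1$ be a stopping time with $M_S\vee M_S'\le K_1$. Then for all $h\in(0,\frac12]$,
\[
\E|M_S-M_S'|\le C\log(1/h)\Big(\E\big[(e^{-M_3}-e^{-M_3'})^2\big]+h+\frac\eta h\Big).
\]
\end{lemma}

\begin{proof}
Write $m:=M\wedge M'$ and $D:=|M-M'|$. We first follow the pair until $D$ is as large as $m$. For $t\in[0,2]$ and $x>0$ let
\[
g(t,x):=\int_0^{2-t}e^{-2x/s}\,\frac{\dd s}s-c_0,\qquad c_0:=\frac12\int_0^1e^{-2K_1/s}\,\frac{\dd s}s .
\]
Then $\partial_xg=-x^{-1}e^{-2x/(2-t)}$, and therefore
\begin{equation}\label{eq:g}
\partial_tg+\tfrac x2\partial_x^2g+\tfrac12\partial_xg=0,\qquad-x^{-1}\le\partial_xg\le0,\qquad0\le\partial_x^2g\le x^{-2}.
\end{equation}
We have $g\ge c_0$ for $t\le1$ and $x\le K_1$, and $|g|\le C\log(1/h)$ for $x\ge h$. Also, there is $K_2\ge K_1$ such that $g\le0$ if $t=2$ or $x\ge K_2$.

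Let $U:=2\wedge\inf\{t\ge S:D_t\le h\text{ or }D_t\ge m_t\}$ and $E:=\{h<D_S<m_S\}$. On $E$ we have $h\le D\le m$ throughout $[S,U]$, so the order of $M$ and $M'$ does not change there. Say $m=M'$. Since $2\,\dd\la M,M'\ra\le\dd\la M\ra+\dd\la M'\ra$,
\[
\dd\la D,m\ra\le\tfrac12(q-q')\,\dd t .
\]
As $\partial_xg\le0$, the drift of $D_t\,g(t,m_t)$ is at least
\[
(\alpha-\alpha')g+D\big(\partial_tg+\alpha'\partial_xg+\tfrac12q'\partial_x^2g\big)+\tfrac12(q-q')\partial_xg .
\]
By \eqref{eq:g}, this expression vanishes if $\alpha=\alpha'=0$, $q=M$ and $q'=M'$. Since $h\le D\le m$, it is in general at least
\[
-Ch^{-1}\big(|\alpha|+|\alpha'|+|q-M|+|q'-M'|\big).
\]
The integrands $g$ and $D\,\partial_xg$ of the martingale part are bounded. Hence
\[
c_0\,\E[D_S;E]\le\E\big[D_U\,g(U,m_U);E\big]+C\eta/h .
\]
Let $B:=\{m_U\le D_U\le K_2\}\in\cG_U$. On $E$, the variable $D_Ug(U,m_U)$ can be positive only if $D_U=h$ or $B$ occurs. Off $E$ we have $U=S$, and either $D_S\le h$ or $B$ occurs. Therefore
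\begin{equation}\label{eq:amp1}
\E D_S\le C\log(1/h)\big(\E[D_U;B]+h\big)+C\eta/h .
\end{equation}

It remains to bound $\E[D_U;B]$. For $\lambda>0$ let $v_t^\lambda:=(\frac1\lambda+\frac{3-t}2)^{-1}$, so that $\partial_tv^\lambda=\frac12(v^\lambda)^2$. It\^o's formula and \eqref{eq:feller} give, for any stopping time $U\le3$,
\begin{equation}\label{eq:laplace}
\E\Big|\E\big[e^{-\lambda M_3}\,\big|\,\cG_U\big]-e^{-v^\lambda_UM_U}\Big|\le(\lambda+\lambda^2)\,\eta .
\end{equation}
Put $\Delta:=|e^{-M_3}-e^{-M_3'}|$. On $B$ we have $m_U+D_U\le2K_2$, and $v^1_U\in[\frac25,1]$. So \eqref{eq:laplace} with $\lambda=1$ yields
\[
c_1\E[D_U;B]\le\E[\Delta;B]+4\eta
\]
for some $c_1=c_1(K_2)>0$. Since $\Delta\le M_3+M_3'$, for every $\kappa>0$ we have
\[
\Delta\le\kappa^{-1}\Delta^2+\kappa\wedge\Delta\le\kappa^{-1}\Delta^2+2\kappa\big(1-e^{-M_3/\kappa}\big)+2\kappa\big(1-e^{-M_3'/\kappa}\big).
\]
Apply \eqref{eq:laplace} with $\lambda=1/\kappa$. We have $v_U^\lambda\le2$ because $U\le2$, and $M_U+M_U'\le3D_U$ on $B$. Thus
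\[
\E[\Delta;B]\le\kappa^{-1}\E\Delta^2+12\kappa\,\E[D_U;B]+C_\kappa\eta .
\]
The choice $\kappa=c_1/24$ gives $\E[D_U;B]\le C(\E\Delta^2+\eta)$. Insert this in \eqref{eq:amp1}.
\end{proof}

\subsection{Proof of Theorem~\ref{T:break}}

We proceed in four steps. All constants are independent of $\theta$.

\step{Step 1. Reduction to a self-improving bound.}
For an $\eps$-model started from an island, let $M_t:=\la X_t,\psi\ra$ and $F:=e^{-M_3}$. Define
\[
\rho(\theta):=\inf\big\{\cS_\theta(F)+\delta^{-6}\,\P(\tau<3)\big\},
\]
where the infimum runs over all such models. We claim that, for $\delta$ and then $\eps$ small enough,
\begin{gather}
\rho(\tfrac12)\ge\delta,\label{eq:base}\\
\rho(\theta)\ge\delta\ \Longrightarrow\ \rho(\theta)\ge2\delta\qquad\text{for every }\theta\in[\tfrac12,1).\label{eq:improve}
\end{gather}
By \eqref{eq:sens} we have $\rho(\sqrt\theta)\ge\frac12\rho(\theta)$. Induction then gives $\rho(\theta_j)\ge\delta$ for $\theta_j:=2^{-2^{-j}}$ and all $j\ge0$. For any one model, $\cS_{\theta_j}(F)\to0$ by \eqref{eq:sens}. Hence $\delta^{-6}\P(\tau<3)\ge\delta$, which is the theorem.

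In proving \eqref{eq:base} and \eqref{eq:improve} we need only consider models with
\begin{equation}\label{eq:rare}
\P(\tau<3)\le2\delta^7 .
\end{equation}
For these, $M$ is a $C\delta^3$-Feller process by Lemma~\ref{L:mass}. Then \eqref{eq:laplace} with $U=0$ and $\lambda=1,2$ gives
\[
\operatorname{Var}(F)\ge e^{-M_0/2}-e^{-4M_0/5}-C\delta^3\ge c,
\]
because $M_0\in(1,2)$. This proves \eqref{eq:base}. From now on we assume $\rho(\theta)\ge\delta$, fix a model satisfying \eqref{eq:rare}, and show that $\cS_\theta(F)\ge2\delta$.

\step{Step 2. The contribution of one small island.}
Denote by $\sigma',M',N'$ the processes $\sigma,M,N$ evaluated at $W'$. Let $(\cG_t)$ be the augmented filtration of $(W,W')$. Both $W$ and $W'$ are white noises in this filtration, so $M$ and $M'$ are $C\delta^3$-Feller processes in it. Moreover
\begin{equation}\label{eq:H}
H_t:=\la N-N'\ra_t=\int_0^t\!\!\int\psi^2\,\Sigma\;\dd x\,\dd s,\qquad
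\Sigma:=|\sigma|^2+|\sigma'|^2-2\theta\,\sigma\cdot\sigma'\ge0 .
\end{equation}

For $0\le k<k_*$, define the $\cF_{t_k}$-measurable event
\[
E_k:=\big\{\tau>t_k,\ \ X_{t_k}\in\cO,\ \ \P(\tau<t_{k+1}\,|\,\cF_{t_k})\le\tfrac12\delta^7\big\}.
\]
On $E_k$, choose rational centres $y_1,\dots,y_n$ as in the definition of $\cO$, in an $\cF_{t_k}$-measurable way. Set
\[
\psi_i:=\psi\big((\cdot-y_i)/\sqrt\delta\big),\qquad
H_{k,i}:=\delta^{-2}\int_{t_k}^{t_{k+1}}\!\!\int\psi_i^2\,\Sigma\;\dd x\,\dd s .
\]
We claim that
\begin{equation}\label{eq:one}
\E[H_{k,i}\wedge1\,|\,\cG_{t_k}]\ge\delta/20\qquad\text{on }E_k .
\end{equation}

To see this, freeze both $W$ and $W'$ up to time $t_k$. Their increments after $t_k$, zoomed at $(y_i,\delta)$, form again a pair of noises with correlation $\theta$. By Lemma~\ref{L:restart}, the zoom of $u$ is an $\eps$-model started from an island. Its functional is
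\[
F_i=e^{-(m_i+A_i+N_i)},\qquad m_i:=\delta^{-1}\la X_{t_k},\psi_i\ra,\qquad
N_i:=\delta^{-1}\int_{t_k}^{t_{k+1}}\!\!\int\psi_i\,\sigma\,\dd W,
\]
where the integrated drift $A_i$ satisfies $\E|A_i|\le C\delta^3$ by Lemma~\ref{L:mass}. The assumption $\rho(\theta)\ge\delta$ and the last condition in $E_k$ give $\cS_\theta(F_i)\ge\delta/2$.

Let $N_i'$ be defined like $N_i$, with the same $\psi_i$ but with $\sigma'$ and $W'$. The past being frozen, $N_i'$ is a function of the increments of $W'$ after $t_k$. Note that the primed process need not have an island at $y_i$. The map $x\mapsto e^{-x^+}$ is $1$-Lipschitz with values in $[0,1]$, so \eqref{eq:predict} gives
\[
\frac\delta4\le\E\Big[\big(F_i-e^{-(m_i+N_i')^+}\big)^2\Big]\le2\,\E|A_i|+2\,\E\big[(N_i-N_i')^2\wedge1\big].
\]
Now $N_i-N_i'$ is the final value of a continuous martingale started at $0$, with total quadratic variation $H_{k,i}$. Stopping it when the quadratic variation reaches $1$, we get
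\[
\E\big[(N_i-N_i')^2\wedge1\big]\le\E[H_{k,i}\wedge1]+\P(H_{k,i}\ge1)\le2\,\E[H_{k,i}\wedge1].
\]
This proves \eqref{eq:one} for small $\delta$.

\step{Step 3. Summing over islands.}
Let
\[
\xi_k:=\ind_{E_k}\,\frac1n\sum_{i=1}^n(H_{k,i}\wedge1)\in[0,1],\qquad
\Xi:=\sum_{k<k_*}\xi_k,\qquad
\Lambda:=\frac\delta{20}\sum_{k<k_*}\ind_{E_k}\le1 .
\]
For each $k$ the functions $\psi_i$ have disjoint supports contained in $[-\ell,\ell]$, so $\sum_i\psi_i^2\le\psi^2$. Since $\Sigma\ge0$ and $t_{k_*}\le1$, \eqref{eq:H} gives
\begin{equation}\label{eq:HXi}
H_1\ge n\delta^2\,\Xi .
\end{equation}

By Markov's inequality and \eqref{eq:rare},
\[
\sum_{k<k_*}\P\Big(\tau>t_k,\ \P(\tau<t_{k+1}\,|\,\cF_{t_k})>\tfrac12\delta^7\Big)\le2\delta^{-7}\sum_{k<k_*}\P(t_k<\tau<t_{k+1})\le4 .
\]
An island is a seed, so Proposition~\ref{P:many} applies. For small $\delta$ it gives
\[
\E\Lambda\ge\frac\delta{20}\big(k_*(\pi_0-2\delta^7)-4\big)\ge\frac{\pi_0}{150}.
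\]
By \eqref{eq:one} and the bound $e^{-x}\le1-x/2$ on $[0,1]$, we have $\E[e^{-\xi_k}|\cG_{t_k}]\le\exp(-\frac\delta{40}\ind_{E_k})$. Since $\xi_k$ is $\cG_{t_{k+1}}$-measurable, iterating yields $\E[e^{-\Xi+\Lambda/2}]\le1$. Hence
\[
1\ge\E\big[e^{-\Xi}(1+\tfrac12\Lambda)\big]\ge1+\tfrac12\E\Lambda-\tfrac32\E[\Xi\wedge1].
\]
With $c_2:=\pi_0/900$, it follows from \eqref{eq:HXi} that
\begin{equation}\label{eq:Hlow}
\E[H_1\wedge n\delta^2]\ge2c_2\,n\delta^2 .
\end{equation}

\step{Step 4. Amplification.}
Let $K_1:=6/c_2$ and
\[
S:=1\wedge\inf\{t:\ H_t\ge n\delta^2\ \text{ or }\ M_t\vee M_t'\ge K_1\}.
\]
The process $M_t+\int_0^t\alpha_s^-\dd s$ is a non-negative submartingale with mean at most $3$. Thus $\P(\sup_{t\le1}M_t\ge K_1)\le3/K_1$, and the same holds for $M'$. By \eqref{eq:Hlow}, $\E H_S\ge c_2n\delta^2$.

Put $Z:=N_S-N_S'$. Then $\E Z^2\ge c_2n\delta^2$. Since $H_S\le n\delta^2$, the Burkholder--Davis--Gundy inequality gives $\E Z^4\le C(n\delta^2)^2$. By H\"older's inequality,
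\[
\E|Z|\ge(\E Z^2)^{3/2}(\E Z^4)^{-1/2}\ge c\sqrt n\,\delta\ge c\,\delta^{1-\gamma/2}.
\]
As $M_0=M_0'$, we get $\E|M_S-M_S'|\ge c\,\delta^{1-\gamma/2}-C\delta^3$. Lemma~\ref{L:amp} with $h=\delta$ and $\eta=C\delta^3$ now gives
\[
\cS_\theta(F)\ge\frac{c\,\delta^{1-\gamma/2}}{\log(1/\delta)}-C\delta .
\]
The right hand side exceeds $2\delta$ for small $\delta$. This proves \eqref{eq:improve}, and the theorem.\qed

\section{Zeros and strong solutions}\label{S:proofs}

We fix $\delta$ as in Theorem~\ref{T:break}, and a sufficiently small $\eps\le\eps_1$. With $c_*:=\pi_0\delta^7/2$, we have
\begin{equation}\label{eq:seedbreak}
\P(\tau<1)\ge c_*\qquad\text{for every $\eps$-model started from a seed.}
\end{equation}
Indeed, this is clear if $\P(\tau\le\frac12)\ge\pi_0/2$. Otherwise, by Proposition~\ref{P:many}, with probability at least $\pi_0/2$ we have $\tau>\frac12$ and some $X_{1/2}^{y,\delta}$ is an island. On that event, Lemma~\ref{L:restart} and Theorem~\ref{T:break} give $\P(\tau<\frac12+3\delta\,|\,\cF_{1/2})\ge\delta^7$.

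\subsection{Proof of Theorem~\ref{T:local}}

We may take $x_0=0$. Suppose that the event $\{T_0<T,\ a(T_0,0)>0\}$ has positive probability.

\step{Step 1. Reduction to an $\eps$-model.}
Given positive rationals $t_1,a_0,w,B$ with $[-w,w]\subset I$, let $\tau$ be the first time $t\ge t_1$ at which $t=T$, or at which
\[
|a/a_0-1|\ge\eps\quad\text{or}\quad u+\beta\ge B\quad\text{somewhere on }[-w,w].
\]
By continuity, $\P(t_1<T_0<\tau)>0$ for some choice of these numbers. Freeze a realization of the noise up to time $t_1$ for which this event has positive conditional probability. Replace $u$ by $u/a_0$, whose branching rate is $a/a_0$. Then zoom as in Lemma~\ref{L:restart}, with $y=0$ and $r$ so small that $L:=w/\sqrt r\ge1/\eps$ and \eqref{eq:model} holds. We obtain an $\eps$-model with
\[
u(0,0)>0\qquad\text{and}\qquad\P(T_0<\tau)>0 .
\]
We show that this is impossible.

\step{Step 2. The local mass becomes small before the first zero.}
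Let $y_t(s):=s^{-1/2}\la X_t,p_s\ra$. We claim that, a.s.\ on $\{T_0<\tau\}$,
\begin{equation}\label{eq:small}
\text{for every $s_0>0$ there are $t<T_0$ and $s\le s_0$ with }y_t(s)\le77 .
\end{equation}
Since $T_0>0$, it suffices to show that for fixed $s_0\in(0,1]$ the event
\[
E:=\{s_0<T_0<\tau,\ \ y_t(s)>77\text{ for all }t<T_0\text{ and }s\le s_0\}
\]
is null.

Fix $t'\ge s_0$. For $t\in[t'-s_0,t')$ put $s:=t'-t$ and $Z_t:=\la X_t,p_s\ra$. By \eqref{eq:ito} and \eqref{eq:err}, up to time $\tau$ the drift of $Z$ is bounded by $1$, and $\dd\la Z\ra\le s^{-1/2}Z\,\dd t$. While $Z_t\ge77\sqrt s$, the drift of $sZ_t^{-11}$ is therefore at most
\[
Z_t^{-11}\Big(-1+\frac{11s+66\sqrt s}{Z_t}\Big)\le0 .
\]
Work on the event that $\tau>t'-s_0$ and $Z_{t'-s_0}\ge77\sqrt{s_0}$. Stop $sZ_t^{-11}$ at $\tau$ or when $Z_t$ falls below $77\sqrt s$. This gives a non-negative supermartingale whose initial value is at most $C(s_0)$. It exceeds $r^{-11/10}$ with probability at most $C(s_0)r^{11/10}$. Since $\tau$ is bounded, the probability that this happens for some $t'\in r\N$ is $O(r^{1/10})$ as $r\to0$.

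On the other hand, \eqref{eq:ito} applied to the heat kernel shows that, for $0<t\le\tau$ and $x$ near $0$, $u(t,x)$ is the sum of a function that is Lipschitz in $x$ and a stochastic convolution with bounded integrand. By Kolmogorov's criterion, a.s.\ $u(t,\cdot)$ is $\frac25$-H\"older near $0$ for all these $t$. On $E$, choose $t'\in r\N$ with $t'-T_0\in[r,2r)$, where $2r<s_0$. The corresponding supermartingale is not stopped before $T_0$. Since $u(T_0,0)=0$, we have $Z_{T_0}\le C(\omega)r^{1/5}$. Its value at $T_0$ is thus at least $c(\omega)r^{-6/5}$, which exceeds $r^{-11/10}$ for all small $r$. Fatou's lemma gives $\P(E)=0$.

\step{Step 3. Seeds appear at arbitrarily small scales.}
Take $t<T_0$ as in \eqref{eq:small}. Since $u(t,0)>0$, we have $y_t(s)\to\infty$ as $s\downarrow0$. Let $4r\le s_0$ be the smallest $s$ with $y_t(s)=77$, and let $\mu:=X_t^{0,r}$. Then
\[
\la\mu,p_4\ra=2y_t(4r)=154<K,\qquad\la\mu,p_1\ra=y_t(r)>77 .
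\]
Since $p_1\le\ind_{(-3,3)}+\frac14p_4$, we get $\mu((-3,3))>38$. So $\mu$ is a seed. This property is open in $(t,r)$, so we may take $t$ and $r$ rational.

\step{Step 4. Conclusion.}
Every $(\cF_t)$-martingale is continuous, so $\tau$ is predictable. Take stopping times $\tau_j<\tau$ increasing to $\tau$. For $r_0\le\frac1{16}$, let $E(j,r_0)$ be the event that $X_t^{0,r}$ is a seed for some rationals $t\le\tau_j$ and $r\le r_0$.

Restrict $(t,r)$ to a finite set of rational pairs, and decompose according to the first $t$ at which this occurs. Lemma~\ref{L:restart} and \eqref{eq:seedbreak} show that then $\tau<t+r\le\tau_j+r_0$ with conditional probability at least $c_*$. Letting the finite set increase, we obtain
\[
\P(E(j,r_0))\le c_*^{-1}\,\P(\tau<\tau_j+r_0)\xrightarrow[r_0\to0]{}0 .
\]
By Steps 2 and 3, the event $\{T_0\le\tau_j\}$ is a.s.\ contained in $E(j,r_0)$ for every $r_0$. It is therefore null for every $j$. Hence $\P(T_0<\tau)=0$, a contradiction.\qed

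\subsection{Proof of Theorems~\ref{T:scalar} and~\ref{T:WF}}\label{S:hit}

Suppose that a strong solution takes a value in $(0,u_*)$ with positive probability. By continuity, it does so with positive probability at some fixed rational point. Freeze the noise up to that time and move the point to the origin. We obtain a strong solution with deterministic $u_0$ and $0<u_0(0)<u_*$.

Choose $u_1<u_*$ and $w\in(0,1]$ such that $u_0<u_1$ on $[-w,w]$. Let $\tau$ be the first time at which $u$ reaches $u_1$ on $[-w,w]$. Up to time $\tau$, we have $a:=A(u)\ge a_0$ on $[-w,w]$ for some $a_0>0$. We shall find $t_0>0$ such that
\begin{equation}\label{eq:hit}
\P\big(u(t_0,0)=0,\ \tau>t_0\big)>0 .
\end{equation}
This contradicts Theorem~\ref{T:local}, applied with $\beta=C(1+u)^C$.

\step{Step 1. Change of measure.}
For $\lambda>0$, Girsanov's theorem gives a law $\Q_\lambda$ equivalent to $\P$ under which the noise has the bounded drift $-\lambda\operatorname{sgn}(\sigma(u))\ind_{\{|x|\le w\}}$. Under $\Q_\lambda$, the equation acquires the additional drift $-\lambda|\sigma(u)|\ind_{\{|x|\le w\}}\le0$. The mild formulation then gives
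\[
0\le u_t\le P_tu_0+C\int_0^tP_{t-s}(1+u_s)\,\dd s+Z_t,
\]
where $Z$ is the stochastic convolution of $\sigma(u)$. The standard Gronwall argument for coefficients of linear growth \cite[\S6]{S94} uses only this inequality. It bounds $\int\E_{\Q_\lambda}[u(t,x)^k]e^{-|x|}\dd x$ for every $k$, locally uniformly in $t$ and uniformly in $\lambda$. By Kolmogorov's criterion, the supremum of the last two terms over $[0,t_0]\times[-w,w]$ tends to $0$ in probability as $t_0\to0$, uniformly in $\lambda$. So, for all small $t_0$,
\begin{equation}\label{eq:notau}
\Q_\lambda(\tau\le t_0)\le\tfrac18\qquad\text{for all }\lambda>0 .
\end{equation}

Let $\chi$ be smooth with $\ind_{[-w/2,w/2]}\le\chi\le\ind_{[-w,w]}$. Before $\tau$ we have $|\sigma(u)|\ge\sqrt{a_0/u_1}\,u$ on $[-w,w]$. The drift of $\la u_t,\chi\ra$ is therefore at most $C-c\lambda\la u_t,\chi\ra$, and
\begin{equation}\label{eq:push}
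\E_{\Q_\lambda}\big[\la u_t,\chi\ra;\tau>t\big]\le Ce^{-c\lambda t}+C/\lambda .
\end{equation}

\step{Step 2. Reaching zero.}
Let
\begin{equation}\label{eq:U}
U_s(x):=\frac3{a_0s}\,(1+z^2)\,e^{-z^2/2},\qquad z:=x/\sqrt s .
\end{equation}
A direct computation gives
\[
\partial_sU-\tfrac12U''+\tfrac{a_0}2U^2=\frac{3e^{-z^2/2}}{2a_0s^2}\Big(z^2-3+3(1+z^2)^2e^{-z^2/2}\Big)\ge0,
\]
because $(1+z^2)^2e^{-z^2/2}\ge1$ for $z^2\le3$. Also $\int U_s\,\dd x=Cs^{-1/2}$, and $U_s,U_s'$ are bounded on $\{|x|\ge w/2\}$ uniformly in $s$. Hence, before $\tau$, the drift of
\[
\Gamma_t:=\exp\big(-\la u_t,\chi U_{t_0-t}\ra\big)
\]
under $\Q_\lambda$ is at least $-C_1(t_0-t)^{-1/2}$, where $C_1$ does not depend on $\lambda$ or on $t_0\le1$.

Fix $t_0$ such that \eqref{eq:notau} holds and $2C_1\sqrt{t_0}\le\frac18$. By \eqref{eq:push}, we can then fix $\lambda$ such that $\E_{\Q_\lambda}[1-\Gamma_{t_0/2};\tau>t_0/2]\le\frac18$. For $t\in(t_0/2,t_0)$ we obtain
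\[
\E_{\Q_\lambda}[\Gamma_{t\wedge\tau};\tau>t_0/2]\ge\tfrac58,\qquad\text{and so}\qquad\E_{\Q_\lambda}[\Gamma_t;\tau>t_0]\ge\tfrac12 .
\]
If $u(t_0,0)>0$, then $\Gamma_t\to0$ as $t\uparrow t_0$. Thus the event in \eqref{eq:hit} has $\Q_\lambda$-probability at least $\frac12$. This proves \eqref{eq:hit} and Theorem~\ref{T:scalar}.

\smallskip
For Theorem~\ref{T:WF}, take $A(u)=(1-u)^+$ and extend $b$ by zero. A strong solution is then continuous with values in $\{0,1\}$, hence constant. The statement on pathwise uniqueness follows from the existence of solutions and the Yamada--Watanabe theorem.\qed

\subsection{Proof of Theorem~\ref{T:systems}}

(i) Suppose that $uv\not\equiv0$ with positive probability. As in Subsection~\ref{S:hit}, we may assume that $u_0,v_0$ are deterministic and $u_0(0)v_0(0)>0$. The branching rate of $u$ is $a=v$. Choose $u_1,a_0,w>0$ with $u_0<u_1$ and $v_0>a_0$ on $[-w,w]$. Let $\tau$ be the first time at which one of these inequalities fails for $(u_t,v_t)$.

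Define $\Q_\lambda$ by giving $W^1$ the drift $-\lambda$ and $W^2$ the drift $\lambda\varrho/\sqrt{1-\varrho^2}$ on $[-w,w]$. Then $u$ acquires the drift $-\lambda\sqrt{uv}\,\ind_{\{|x|\le w\}}$, and the equation for $v$ is unchanged. Since $\sqrt{uv}\le u+v$, the moment bounds hold for the pair uniformly in $\lambda$. As $v_t-P_tv_0$ is a stochastic convolution, \eqref{eq:notau} follows as before. The rest of the proof of \eqref{eq:hit} uses only that $u\le u_1$ and $a\ge a_0$ on $[-w,w]$ before $\tau$. So \eqref{eq:hit} holds, contradicting Theorem~\ref{T:local}.

Hence $uv\equiv0$ a.s., and both $u$ and $v$ solve the heat equation. Each of them is then either identically zero or everywhere positive, so one of them vanishes.

\smallskip
(ii) Let $v$ be a strong solution. We may again assume that $v_0$ is deterministic and continuous, with $v_0(0)>0$. The process $B_t:=\int_0^t\!\int\sqrt v\,\dd W$ is a Brownian motion adapted to $W$. Put $Z_t:=e^{B_t-t/2}$ and $u:=Zv$. Since $\la v_t,1\ra=1$, the covariation of $Z$ and $\la v,\varphi\ra$ vanishes. It\^o's formula gives
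\[
\partial_tu=\tfrac12\partial_x^2u+\sqrt{Z\,u}\;\dot W .
\]
Theorem~\ref{T:local} applies with $a=Z>0$, and shows that a.s.\ $u(t,0)>0$ for all $t$.

Let $\tau$ be the first time at which $Z=\frac12$, and define $U$ by \eqref{eq:U} with $a_0=\frac12$. Since $u_t$ has finite mass, no cutoff is needed, and $\exp(-\la u_t,U_{t_0-t}\ra)$ is a submartingale up to time $\tau$. Letting $t\uparrow t_0$, we get
\[
\P(u(t_0,0)=0)+\P(\tau\le t_0)\ge e^{-\la u_0,U_{t_0}\ra}\ge e^{-C/\sqrt{t_0}} .
\]
But $\P(\tau\le t_0)\le Ce^{-c/t_0}$. So $\P(u(t_0,0)=0)>0$ for small $t_0$, a contradiction.\qed

\appendix

\section{Islands of super-Brownian motion}\label{A:SBM}

In this appendix we prove \eqref{eq:SBMmany}. Only the law of super-Brownian motion is involved.

\subsection{Known facts}

Let $\bN_y$ be the canonical measure of super-Brownian motion, and let $B$ be a Brownian motion started at $0$. We use the following four facts.

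\step{Clusters} \cite[\S II.7]{P02}.
We have $\bN_y(1-e^{-\la Y_t,f\ra})=V_tf(y)$ and $\bN_y(Y_t\ne0)=2/t$. A \emph{cluster of size $t$ rooted at $y$} is a random measure $\nu$ with law $\bN_y(Y_t\in\cdot\,|\,Y_t\ne0)$. Its zoom $\nu^{y,t}$ is a cluster of size $1$ rooted at $0$, whose mass is exponential with mean $\frac12$. Started from $\mu$, $Y_t$ is a sum of independent clusters of size $t$, rooted at the points of a Poisson process of intensity $2\mu/t$. We take this as the definition when $\mu$ is infinite.

\step{Children.}
By the Markov property, a cluster of size $m>1$ rooted at $0$ is a sum of $J\ge1$ clusters of size $1$, called its children. They are independent given their roots $y_1,\dots,y_J$, and $J$ is geometric with mean $m$. Under $\bN_0$ the roots form a Cox process of intensity $2Y_{m-1}$. The Palm formula \cite[Thm.~4.1.3]{DP91} and time reversal then give, for even $\varphi\ge0$ and $D\in[0,\infty]$,
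\begin{equation}\label{eq:palm}
\E\sum_{j=1}^J\varphi(y_j)\ind_{\{|y_i-y_j|>D\ \forall i\ne j\}}
=m\,\E\Big[\varphi(B_{m-1})\,e^{-\int_0^{m-1}V_sf(B_s)\,\dd s}\Big],\qquad f:=2\,\ind_{[-D,D]} .
\end{equation}
The exponential equals $1$ for $D=0$. It equals $m^{-2}$ for $D=\infty$, since then $V_sf=2/(1+s)$.

\step{Hitting a half-line} \cite[Thm.~3.3]{DIP89}, \cite[\S3]{HP19}.
The function $G(z):=\bN_0(Y_1([z,\infty))>0)$ is continuous and decreases from $2$ to $0$. It satisfies
\begin{equation}\label{eq:G}
\bN_0\big(Y_s([x,\infty))>0\big)=s^{-1}G(x/\sqrt s),\qquad G(z)\le Ce^{-z^2/3}\quad\text{for }z\ge0 .
\end{equation}

\step{The killed Ornstein--Uhlenbeck process} \cite[Thm.~2.3]{MMP17}, \cite[Thm.~2.1]{HP19}.
Let $(\zeta_t)$ be the diffusion with generator $\mathcal A=\frac12\partial_z^2-\frac z2\partial_z$. Let $\phi\ge0$ be continuous with finite limits at $\pm\infty$. The operator $\phi-\mathcal A$ is self-adjoint in $L^2$ of the standard Gaussian measure. Its lowest eigenvalue $\lambda(\phi)$ has a positive continuous eigenfunction $\Psi_\phi$, and
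\[
e^{\lambda(\phi)t}\,\E_z\Big[e^{-\int_0^t\phi(\zeta_s)\dd s}\Big]
\]
converges locally uniformly in $z$ to a positive multiple of $\Psi_\phi(z)$. Finally, Hughes and Perkins \cite{HP19} proved that $\lambda(G)=1$.

\subsection{Counting islands}

We call a child \emph{$D$-lonely} if no other root lies within distance $D$ of its root.

\begin{lemma}\label{L:lonely}
There are $\lambda\in[0,1)$ and $\kappa\in(0,1]$ with the following property. For $D\ge1$ and $m\ge1+(D/\kappa)^2$, a cluster of size $m$ has on average at least $c\,D^{-4}m^{1-\lambda}$ children that are $D$-lonely.
\end{lemma}

\begin{proof}
Let $G_\kappa(z):=G(|z|-\kappa)$. Then $G_0\le G$ and $G_0\ne G$. Self-adjointness gives
\[
\big(\lambda(G)-\lambda(G_0)\big)\int\Psi_G\Psi_{G_0}\,p_1\,\dd z=\int(G-G_0)\Psi_G\Psi_{G_0}\,p_1\,\dd z>0,
\]
so $\lambda(G_0)<1$. Since $G_\kappa\to G_0$ uniformly as $\kappa\to0$, we can fix $\kappa$ with $\lambda:=\lambda(G_\kappa)<1$.

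Let $f=2\,\ind_{[-D,D]}$ and $s_0:=(D/\kappa)^2$. We always have $V_sf\le2/(1+s)$. For $s\ge s_0$, \eqref{eq:G} gives
\[
V_sf(x)\le s^{-1}G\big((|x|-D)/\sqrt s\big)\le s^{-1}G_\kappa(x/\sqrt s).
\]
In the time variable $\log s$, the process $B_s/\sqrt s$ is a stationary version of $\zeta$. The expectation on the right of \eqref{eq:palm}, with $\varphi=1$, is thus at least $c\,(1+s_0)^{-2}(m/s_0)^{-\lambda}\ge c\,D^{-4}m^{-\lambda}$.
\end{proof}

Given $R\ge2$, a cluster of size $s$ rooted at $y$ is \emph{confined} if its support lies in $y+[-R\sqrt s,R\sqrt s]$. Its \emph{territory} is $y+(-2R\sqrt s,2R\sqrt s)$. A \emph{site} of a measure $\nu$ is an interval $z+[-2\ell\sqrt\delta,2\ell\sqrt\delta]$ whose $\nu$-mass belongs to $(\delta,2\delta)$ and lies entirely within distance $R\sqrt\delta$ of $z$. For a cluster $\nu$, let $\#(\nu)$ be the largest number of disjoint sites contained in its territory.

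\begin{lemma}\label{L:sites}
There are $R\ge2$ and $\gamma,c>0$ such that, for small $\delta$, a cluster $\nu$ of any size in $[\frac12,1]$ satisfies $\P(\#(\nu)\ge\delta^{-\gamma})\ge c$.
\end{lemma}

\begin{proof}
We compare $\#(\nu)$ with a supercritical Galton--Watson process. Take $m$ large and $R:=\log m$. For a cluster of size $m$ rooted at $0$, let $E$ be the event that all children are confined and all $|y_j|\le R\sqrt m/2$. Let $\xi$ be the number of $4R$-lonely children on $E$, and $\xi:=0$ off $E$. By \eqref{eq:G} and \eqref{eq:palm} with $D=0$, we have $\P(E^c)\le Cm\,e^{-R^2/8}$. Since $\E J^2\le2m^2$, Lemma~\ref{L:lonely} and the Cauchy--Schwarz inequality give
\[
\E\xi\ge cR^{-4}m^{1-\lambda}-Cm^{3/2}e^{-R^2/16}.
\]
We fix $m$ so large that $\E\xi\ge3$, that $R\ge2$, and that a cluster is confined with probability at least $0.99$. There is then $x_0>0$ such that
\begin{equation}\label{eq:GW}
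\E\big[1-(1-x)^\xi\big]\ge2\min(x,x_0)\qquad\text{for all }x\in[0,1].
\end{equation}

Put $\gamma:=\log2/(4\log m)$. For a cluster $\nu$ of size $s$, define
\[
\Phi(s):=\E\Big[1-e^{-\delta^{2\gamma}\#(\nu)}\,\Big|\,\nu\text{ is confined}\Big].
\]
Decompose a cluster of size $ms$ into children of size $s$, and define $E$ and $\xi$ by scaling. On $E$ the parent is confined. The territories of the lonely children are disjoint, lie in the territory of the parent, and carry no mass of any other child. Given $E$ and the roots, the children are independent clusters conditioned to be confined. By \eqref{eq:GW},
\begin{equation}\label{eq:rec}
\Phi(ms)\ge\E\big[1-(1-\Phi(s))^\xi\big]\ge2\min(\Phi(s),x_0).
\end{equation}

To start the recursion, let $s/\delta\in[16\ell^2,16m\ell^2)$, and decompose a cluster of size $s$ rooted at $0$ into children of size $\delta$. By \eqref{eq:palm} with $D=\infty$, with probability at least $\delta/(2s)$ there is exactly one child and its root lies in $[-\sqrt s,\sqrt s]$. That child is confined and has mass in $(\delta,2\delta)$ with probability at least $e^{-2}-e^{-4}-0.01>0.1$. In this case the parent is confined and has a site in its territory. Therefore $\Phi(s)\ge c\,\delta^{2\gamma}\ell^{-2}$.

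Every $t\in[\frac12,1]$ can be written as $m^ks$ with such an $s$. Then $2^k=(t/s)^{4\gamma}\ge c\,(\delta\ell^2)^{-4\gamma}$, so that $2^k\Phi(s)\ge1$ for small $\delta$. Iterating \eqref{eq:rec} gives $\Phi(t)\ge x_0$. Consequently, a cluster $\nu$ of size $t$ satisfies
\[
\P\big(\#(\nu)\ge\delta^{-\gamma}\,\big|\,\nu\text{ is confined}\big)\ge x_0-\delta^\gamma.\qedhere
\]
\end{proof}

\begin{proposition}\label{P:SBM}
There is $\pi_0>0$ such that \eqref{eq:SBMmany} holds for all small $\delta$ and all $t\in[\frac12,1]$.
\end{proposition}

\begin{proof}
Write $Y_t=Y^{\rm in}+Y^{\rm out}$, where $Y^{\rm in}$ is the sum of the clusters rooted in $[-K,K]$. The two terms are independent. Since $1/K\le\mu([-K,K])\le C$, with probability at least $c$ the measure $Y^{\rm in}$ consists of a single cluster. By Lemma~\ref{L:sites} and the exponential tail of the mass, with conditional probability at least $c$ this cluster has mass at most $C$ and has $n$ disjoint sites in its territory. The territory lies in $(-3K,3K)$.

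By \eqref{eq:G}, $\bN_y(Y_t([-3K,3K])>0)\le Cp_4(y)$. Hence $Y^{\rm out}([-3K,3K])=0$ with probability at least $e^{-CK}$. Moreover $\E\la Y^{\rm out},e^{-x^2}\ra\le C\la\mu,p_4\ra\le CK$. Using Markov's inequality, we find constants $\pi_0,C>0$ such that the following event has probability at least $2\pi_0$:
\[
Y_t\text{ has $n$ disjoint sites in }(-3K,3K),\qquad\text{and}\qquad\la Y_t,e^{-x^2}\ra\le C .
\]

On this event, let $y$ be the centre of one of the sites, and let $\nu:=Y_t^{y,\delta}$. Then $\nu=\nu_1+\nu_2$, where $\nu_1$ is carried by $[-R,R]$ and has mass in $(1,2)$, and $\nu_2$ is carried by $\{|x|>2\ell\}$. For $|x|>2\ell$ and $z\in\{0,\pm\ell\}$ we have $p_4(x-z)\le e^{-\ell^2/16}e^{-x^2/64}$. Also $\la\nu,e^{-x^2/64}\ra\le C\delta^{-1}\la Y_t,e^{-x^2}\ra$ for small $\delta$. Thus
\[
\la\nu_2,p_4(\cdot-z)\ra\le C\delta^{-1}e^{-\ell^2/16},\qquad
\la\nu_1,p_4(\cdot\pm\ell)\ra\le2e^{-(\ell-R)^2/8},\qquad\la\nu_1,p_4\ra\le1 .
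\]
Since $\ell=\log(1/\delta)$, the first two bounds are $o(\delta^3)$. So $\nu$ is an island for small $\delta$. The centres of disjoint sites are more than $4\ell\sqrt\delta$ apart. All these conditions are open in the centres, which may therefore be taken rational. Hence $Y_t\in\cO$.
\end{proof}

\end{document}
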